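\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ua}{\mathbf{a}}
\newcommand{\uc}{\mathbf{c}}
\newcommand{\uf}{\mathbf{f}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\uM}{\mathbf{M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

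\begin{document}

\title[Parametric geometry of numbers for Fuchsian functions]
{Parametric geometry of numbers and the subspace theorem for Fuchsian functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Schmidt's subspace theorem over $\bC(T)$, for linear forms whose
coefficients satisfy Fuchsian differential equations, with the usual term
$\epsilon h$ replaced by $O((\log h)^2)$. The underlying estimate
determines the successive minima uniformly for all weights. It follows
that any linearly independent Fuchsian series form a perfect system up to
an error of the same order, for all multi-indices.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The parametric geometry of numbers of Schmidt and Summerer \cite{SS2013}
was carried over to fields of rational functions by Roy and Waldschmidt
\cite{RW2017}. They described all possible behaviors of the successive
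minima, and showed that the perfect systems of Mahler \cite{Ma1968} give
the most balanced one. Few systems are known to be perfect, and the
proofs rest on explicit formulas, on positivity, or on a Wronskian. Our
goal is to show that, up to the square of a logarithm, this behavior is
shared by all solutions of Fuchsian differential equations.

Let $K=\bC(T)$. For each place $v\in\bP^1(\bC)$, we denote by $\ord_v$
the order at $v$ and by $K_v$ the completion of $K$, which is
$\bC((T-v))$ or $\bC((1/T))$. We put $|f|_v=\mathrm{e}^{-\ord_v(f)}$ and
write $\|\ \|_v$ for the maximum norm. The order $\ord_v(\ux)$ of a
vector is the least order of its coordinates, and the height of a
non-zero point $\ux\in K^n$ is $h(\ux)=-\sum_v\ord_v(\ux)$. Throughout,
we write
\[
 \Lambda(t)=\big(\log(2+t)\big)^2\quad (t\ge0).
\]

We call an element of $K_v$ \emph{Fuchsian} if it satisfies a non-zero
homogeneous linear differential equation over $K$ whose singular points
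in $\bP^1(\bC)$ are all regular. No condition is placed on the order, the
exponents or the monodromy of that equation. Fuchsian series converge
and form a $K$-algebra. They include the algebraic functions, the
polylogarithms, the hypergeometric series ${}_{p+1}F_p$ with arbitrary
complex parameters, and all $G$-functions. Our first main result is the
following.

\begin{theoremA}
Let $S$ be a finite set of places of $K$. For each $v\in S$, let
$M_{v,1},\dots,M_{v,n}$ be linearly independent linear forms in $n$
variables whose coefficients are quotients of Fuchsian elements of $K_v$.
There are a constant $C$ and finitely many proper subspaces of $K^n$
such that each $\ux\in K^n$ outside these subspaces satisfies
\[
 \sum_{v\in S}\sum_{i=1}^n
   \big(\ord_v M_{v,i}(\ux)-\ord_v(\ux)\big)
 \le n\,h(\ux)+C\Lambda(h(\ux)).
\]
\end{theoremA}

The question goes back to Kolchin \cite{Ko1959}. For solutions of linear
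differential equations, the analogues of the theorems of Roth and
Schmidt, with an error $\epsilon h(\ux)+O_\epsilon(1)$, are due to
D.~V.~and G.~V.~Chudnovsky \cite{CC1983} and to Osgood \cite{Os1985};
see also Wang \cite{Wa2004} for algebraic coefficients. These proofs use
Wronskians whose order grows with $1/\epsilon$. To our knowledge, they
give no error term smaller than a positive power of $h(\ux)$.

We deduce Theorem A from a parametric statement, Theorem
\ref{thm:parametric}. It shows that the logarithms of the successive
minima, for any family of weights $\uc$, lie within
$O(\Lambda(\|\uc\|))$ of the slopes introduced by Faltings and
W\"ustholz \cite{FW1994}. The uniformity in $\uc$ allows us to treat all
multi-indices at once in our second main result.

Recall from \cite{RW2017} that, for $\uu\in K_\infty^n$ of norm $1$ and
$q\ge0$, the number $L_{\uu,i}(q)$ is the least $t$ for which the points
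$\ux\in\bC[T]^n$ with $\|\ux\|_\infty\le\mathrm{e}^t$ and
$|\uu\cdot\ux|_\infty\le\mathrm{e}^{t-q}$ span a space of dimension at
least $i$.

\begin{theoremB}
Let $f_1,\dots,f_n\in\bC[[T]]$ be Fuchsian and linearly independent over
$K$. There is a constant $C$ such that
\[
 \ord_0(a_1f_1+\cdots+a_nf_n)
 \le \deg(a_1)+\cdots+\deg(a_n)+C\Lambda\big(\max_i\deg(a_i)\big)
\]
for all non-zero $a_1,\dots,a_n\in\bC[T]$. If the point
$\uu=(f_1(1/T),\dots,f_n(1/T))$ has norm $1$, then
\[
 L_{\uu,i}(q)=q/n+O(\Lambda(q))\quad(1\le i\le n,\ q\ge0).
\]
\end{theoremB}

A conjecture associated with Gonchar and the Chudnovskys predicts a
bounded error in statements of this kind. This is classical when the
$K$-span of $f_1,\dots,f_n$ is stable under differentiation, by
Shidlovskii's lemma (see \cite{BB1985}). For $n=2$, it also holds for
classes of functions with branch points in general position, by the
strong asymptotics of Aptekarev and Yattselev \cite{AY2015}. We do not
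obtain a bounded error here, and we do not treat irregular singular
points such as that of the exponential function.

The proof uses no Wronskian. In Section \ref{sec:norms}, we place the
coefficients of the forms in a field $\cK$ of multivalued functions, and
consider the norms on $\cK^n$ for the \emph{trivial} absolute value of
$\cK$. They form a Euclidean building on which monodromy acts
semi-linearly. In Section \ref{sec:harmonic}, we attach to a family of
weights a harmonic map into this building. In Section
\ref{sec:structure}, we show that this map is described by a bounded
number of bases. In Section \ref{sec:stable}, we replace these bases by
others from a fixed finite list and evaluate them on $\ux$. This gives a
function on the sphere which is nearly subharmonic, and so cannot have a
large logarithmic singularity. The two theorems follow in Sections
\ref{sec:minima} and \ref{sec:adelic}, together with Fuchsian analogues
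of the adelic estimate of \cite{RW2017} and of Baker's inequality
\cite{Ba1964} related to Littlewood's conjecture.

Several ideas are borrowed. The passage from stability to a harmonic map
with logarithmic singularities follows the pattern of Simpson
\cite{Si1990}. The holomorphic differentials attached to a harmonic map
into a building originate in the work of Gromov and Schoen
\cite{GS1992}, and such maps were related to asymptotic problems for
differential equations in \cite{KNPS2015}. Our map plays the role that
the extremal compact set of Stahl \cite{St1997} and the Riemann surface
of Nuttall \cite{Nu1984} play in Pad\'e approximation. The reduction to
stable weights is that of \cite{FW1994,EF2013}.

\section{Fuchsian functions and norms}
\label{sec:norms}

Until the end of Section \ref{sec:minima}, we fix a finite set $S$ of
places containing $0$ and $\infty$. We denote by $\cO_S$ the ring of
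elements of $K$ with no pole outside $S$. We write $z$ for $T$ viewed as
a complex variable, and $\dist(z,S)$ for the distance from $z$ to
$S\cap\bC$.

\subsection{The field of coefficients}
\label{ssec:field}

Let $\cU$ be the universal covering of $X=\bP^1(\bC)\setminus S$, and
let $\Gamma$ be its group of deck transformations. Let $\cR$ be the ring
of holomorphic functions on $\cU$ which satisfy a Fuchsian equation, and
let $\cK\supseteq K$ be its field of quotients. The group $\Gamma$ acts
on both by $(\gamma g)(p)=g(\gamma^{-1}p)$.

For each $v\in S$, choose a constant multiple $z_v$ of $z-v$ (of $1/z$ if
$v=\infty$) so that the discs $|z_v|\le2$ are pairwise disjoint. Choose
a component $\cU_v$ of the preimage of $\{0<|z_v|<2\}$ in $\cU$ and a
generator $\gamma_v$ of its stabilizer. Let $\cK_v$ be the subfield of
$\cK$ fixed by $\gamma_v$. A Fuchsian element of $K_v$ whose equation has
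all its singular points in $S$ continues from $\cU_v$ to an element of
$\cR\cap\cK_v$.

\begin{lemma}
\label{lemma:descent}
On $\cU_v$, the elements of $\cK_v$ are meromorphic at $v$, so that
$\cK_v$ embeds in $K_v$. The subfield of $\cK$ fixed by $\Gamma$ is $K$.
A subspace of $\cK^n$ stable under $\gamma_v$ (resp.\ $\Gamma$) has a
basis in $\cK_v^n$ (resp.\ $K^n$).
\end{lemma}

\begin{proof}
Near $v$, an element of $\cR$ is a finite linear combination of the
functions $z_v^\rho(\log z_v)^j$ with $0\le\operatorname{Re}\rho<1$ and
$j\ge0$, whose coefficients are meromorphic at $v$. These functions are
linearly independent over the single-valued meromorphic functions on a
punctured disc, as the action of $\gamma_v$ shows. So, if $g_1,g_2\in\cR$
and $g=g_1/g_2$ is fixed by $\gamma_v$, then $g$ is the quotient of a
coefficient of $g_1$ by the corresponding coefficient of $g_2$. This
proves the first assertion, and the second follows. For the last one,
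take the basis in reduced echelon form, which is unique.
\end{proof}

Cut $\bC$ along disjoint parallel half-lines issuing from the points of
$S\cap\bC$. By a \emph{tile} we mean the closure in $\cU$ of a lift of
the cut plane. Each tile meets finitely many others, and a segment
crosses each cut at most once. Thus, the lifts of discs of $X$ which meet
a given tile all lie in a fixed finite union of tiles. We fix a finite
union of tiles $\Omega$ which contains a lift of each disc of $X$ and,
for each $v\in S$, a lift in $\cU_v$ of each point with $0<|z_v|<2$. The
set
\[
 \Gamma_0=\{\gamma\in\Gamma\,;\,\gamma\Omega\cap\Omega\ne\emptyset\}
\]
is finite. For a disc $D$, we denote by $kD$ the concentric disc whose
radius is $k$ times as large.

\begin{lemma}
\label{lemma:mean}
For each $g\in\cK^\times$, there is a constant $C(g)$ with the following
property. Let $0<r\le1/2$, and let $D\subseteq\{|z|\le3/r\}$ be a disc of
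radius at least $r^3$ with $4D\subseteq X$. Then the mean value of
$\big|\log|g|\big|$ on any lift of $D$ meeting $\Omega$ is at most
$C(g)\log(1/r)$.
\end{lemma}

\begin{proof}
We may assume that $g\in\cR$. Let $m$ be the order of a Fuchsian equation
for $g$, and let $S'$ be the union of $S$ with its singular points. In a
sector at a regular singular point, a fundamental matrix and its inverse
have moderate growth. So, on any fixed finite union of tiles, we have
\[
 |g|\le\Big(2+|z|+\frac1{\dist(z,S)}\Big)^{C},\qquad
 \max_{0\le j<m}|g^{(j)}|\ge\Big(2+|z|+\frac1{\dist(z,S')}\Big)^{-C},
\]
where $C$ denotes various constants depending on $g$. The first estimate
gives $\log|g|\le C\log(1/r)$ on the lift of $2D$. Apply the second one at
a point of $\frac12D$ at distance at least $r^3/C$ from $S'$. By Cauchy's
inequalities, we get $\log|g|\ge-C\log(1/r)$ at some point of $D$.
Finally, a subharmonic function which is at most $A$ on $2D$ and at least
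$-A$ somewhere in $D$ has mean absolute value $O(A)$ on $D$.
\end{proof}

\subsection{The space of norms}

We view the elements $\ell$ of $\cK^n$ as linear forms. We use additive
notation and call \emph{norm} a map $w\colon\cK^n\to\bR\cup\{-\infty\}$
which takes the value $-\infty$ exactly at $0$ and satisfies
\[
 w(g\ell)=w(\ell)\quad(g\in\cK^\times),\qquad
 w(\ell+\ell')\le\max\{w(\ell),w(\ell')\}.
\]
The subspaces $\{w\le s\}$ with $s\in\bR$ form the \emph{flag} of $w$. A
basis $(\ell_1,\dots,\ell_n)$ is \emph{orthogonal} for $w$ if
$w(\sum g_k\ell_k)=\max\{w(\ell_k)\,;\,g_k\ne0\}$ for all $g_k\in\cK$.
Equivalently, it is \emph{adapted} to the flag of $w$, in the sense that
each member of the flag is spanned by part of the basis. The numbers
$w(\ell_k)$, listed as $\lambda_1\le\cdots\le\lambda_n$, then depend only
on $w$. They form its \emph{spectrum}, and their sum is denoted
$\tr(w)$. For an arbitrary basis, we have Hadamard's inequality
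\begin{equation}
\label{eq:Hadamard}
 w(\ell_1)+\cdots+w(\ell_n)\ge\tr(w),
\end{equation}
with equality exactly when the basis is orthogonal. The flag has a member
of dimension $k$, with $0<k<n$, if and only if the \emph{gap}
$\lambda_{k+1}-\lambda_k$ is positive.

Any two norms $w,w'$ have a common orthogonal basis $(\ell_k)$, and we
put
\[
 d(w,w')^2=\sum_k\big(w(\ell_k)-w'(\ell_k)\big)^2,\quad
 \langle w,w'\rangle=\sum_kw(\ell_k)w'(\ell_k),\quad
 |w|^2=\langle w,w\rangle.
\]
With this distance, the space $\cB$ of norms is the product
$\bR\times\cB_0$, where $\cB_0=\{\tr=0\}$ is the Euclidean cone over the
spherical building of $\mathrm{SL}_n(\cK)$. Thus $\cB_0$ is a Euclidean
building in the sense of \cite{KL1997}, and in particular a complete
$\mathrm{CAT}(0)$ space. An apartment consists of the norms for which a
given basis is orthogonal. The group $\Gamma$ acts by isometries through
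$(\gamma w)(\gamma\ell)=w(\ell)$. For fixed $\xi\in\cB$, the function
\[
 w\longmapsto-\langle w,\xi\rangle
 =|\xi|\lim_{t\to\infty}\big(d(w,t\xi)-t|\xi|\big)
\]
is convex and $|\xi|$-Lipschitz.

We have $|w(\ell)-w'(\ell)|\le d(w,w')$ for each $\ell\ne0$. Hence a
member of the flag of $w$ whose gap exceeds $2d(w,w')$ also belongs to
the flag of $w'$. In particular, members of a flag persist under small
perturbations of the norm.

\begin{lemma}
\label{lemma:rounding}
Let $G\subseteq\Gamma$, and suppose that $d(w,\gamma w)\le\delta$ for each
$\gamma\in G$. There is a norm $w^\flat$ with
$d(w,w^\flat)\le2n^2\delta$ whose flag consists of $G$-stable members of
the flag of $w$.
\end{lemma}

\begin{proof}
By the above, the members of the flag with gap larger than $2\delta$ are
$G$-stable. Keep $\lambda_1$ and these gaps, and reduce the other gaps to
$0$.
\end{proof}

\subsection{Weights}
\label{ssec:weights}

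A \emph{system} $\uM$ consists of a basis $(M_{v,1},\dots,M_{v,n})$ of
$\cK_v^n$ for each $v\in S$. A \emph{weight} is a family of real numbers
$\uc=(c_{v,i})$, and we put $\|\uc\|=\max|c_{v,i}|$. Let $\xi_v$ be the
norm for which $(M_{v,i})_i$ is orthogonal with
$\xi_v(M_{v,i})=-c_{v,i}$. It is fixed by $\gamma_v$.

For a subspace $U$ of $K^n$, define
\[
 c_v(U)=\max_I\sum_{i\in I}c_{v,i},\qquad
 \uc(U)=\sum_{v\in S}c_v(U),
\]
where $I$ runs through the sets for which $(M_{v,i})_{i\in I}$ restricts
to a basis of the dual of $U\otimes\cK_v$. We say that $\uc$ is
\emph{stable} if $\uc(K^n)=0$ and $\uc(U)>0$ whenever $0\ne U\ne K^n$.
Note that $\uc(U)$ takes only finitely many values.

Let $I$ realize the maximum. For each $j\notin I$, there is a unique form
\begin{equation}
\label{eq:Mprime}
 M'_{v,j}=M_{v,j}-\sum_{i\in I}\kappa_{j,i}M_{v,i}
 \quad(\kappa_{j,i}\in\cK_v)
\end{equation}
which vanishes on $U$. If $\kappa_{j,i}\ne0$, we may exchange $i$ for $j$
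in $I$, and so $c_{v,i}\ge c_{v,j}$. It follows that the forms $M'_{v,j}$
are a basis of the annihilator $U^\perp\subseteq\cK^n$, orthogonal for
$\xi_v$, with $\xi_v(M'_{v,j})=-c_{v,j}$. Thus
\begin{equation}
\label{eq:trace}
 \tr(\xi_v|U^\perp)=c_v(U)-c_v(K^n).
\end{equation}
Suppose that $\uc(K^n)=0$, and that the non-zero proper members of the
flag of a norm $w$ are $U_1^\perp,\dots,U_m^\perp$, with gaps
$g_1,\dots,g_m$. In a common orthogonal basis, we find
$\langle w,\xi_v\rangle=\lambda_n\tr(\xi_v)-\sum_jg_j\tr(\xi_v|U_j^\perp)$,
and therefore
\begin{equation}
\label{eq:pairing}
 -\sum_{v\in S}\langle w,\xi_v\rangle=\sum_{j=1}^mg_j\,\uc(U_j).
\end{equation}

\section{A harmonic family of norms}
\label{sec:harmonic}

In this section and the next two, we assume that $n\ge2$, and we fix a
system $\uM$ and a stable weight $\uc$.

\subsection{Harmonic maps}

We use the theory of Korevaar and Schoen \cite[\S\S1--2]{KS1993} for maps
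$W$ from a Riemann surface to a complete $\mathrm{CAT}(0)$ space. Such a
map has an energy $E(W)=\int|\nabla W|^2$, and is called \emph{harmonic}
if it minimizes this energy locally. We need the following facts.
\begin{itemize}
\item[(H1)] The energy is convex under geodesic interpolation and lower
semicontinuous under $L^2$ convergence. If $\phi$ is a real
$k$-Lipschitz function, then $|\nabla(\phi\circ W)|\le k|\nabla W|$.
\item[(H2)] On a compact surface with smooth non-empty boundary, each map
of finite energy has the same boundary values as a unique map of least
energy. Maps with equal boundary values may be glued, and the energies
add.
\item[(H3)] On each compact subset of the interior, a harmonic map is
Lipschitz with constant $O(E(W)^{1/2})$.
\item[(H4)] If $W$ and $W'$ are harmonic, then $d(W,W')^2$ is subharmonic.
\end{itemize}
These facts apply, with the same proofs, to equivariant maps on a
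covering, the energy being computed on the base.

A point is \emph{regular} for a map into a building if some neighborhood
of it is mapped into one apartment. The next result is due to Gromov and
Schoen \cite{GS1992} for locally finite buildings, and to Breiner, Dees
and Mese \cite{BDM2024} in general.

\begin{theorem}
\label{thm:regularity}
For a harmonic map from a Riemannian domain to a Euclidean building, not
necessarily locally finite, the non-regular points form a closed set of
Hausdorff codimension at least $2$.
\end{theorem}

\subsection{Construction of the map}

On $\cU_v$, we use the coordinates $t=-\log|z_v|$ and $\theta=\arg z_v$.

\begin{theorem}
\label{thm:existence}
There is a $\Gamma$-equivariant harmonic map $W\colon\cU\to\cB$,
$p\mapsto W_p$, such that $d(W,t\xi_v)$ is bounded on
$\cU_v\cap\{t\ge0\}$ for each $v\in S$.
\end{theorem}

\begin{proof}
In this proof only, constants may depend on $\uc$. Since
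$\sum_v\tr(\xi_v)=0$, the function
$H=-\sum_{v\ne\infty}\tr(\xi_v)\log|z-v|$ is harmonic on $X$ and equals
$t\tr(\xi_v)+O(1)$ near each $v\in S$. So it suffices to solve the problem
in $\cB_0$ for the norms $\xi^0_v=\xi_v-\tr(\xi_v)/n$, and then to add
$H/n$.

For $s\ge0$, let $X_s$ be the complement in $X$ of the punctured discs
$t>s$. For an equivariant map $W$ to $\cB_0$ of locally finite energy,
put
\[
 G(W,s)=E(W|X_s)+\sum_{v\in S}\int_{t=s}
   \big(s|\xi_v^0|^2-2\langle W,\xi_v^0\rangle\big)\,d\theta,
\]
where each integral is over one turn in $\cU_v$. By (H1), we have
$|\nabla W|^2-2\partial_t\langle W,\xi^0_v\rangle+|\xi^0_v|^2\ge0$, so
$G(W,s)$ is non-decreasing in $s$. Define
\[
 \cE(W)=\lim_{s\to\infty}G(W,s)=\sup_{s\ge0}\int_s^{s+1}G(W,s')\,ds',
\]
and put $\cE(W)=\infty$ if the energy is not locally finite. Let $W^0$ be
the equivariant map which equals $t\xi^0_v$ on $\cU_v\cap\{t\ge0\}$ and
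is the zero norm over $X_0$. It is harmonic where $t>0$, and
$\cE(W^0)=0$.

We first show that there is a constant $R$ with the following property:
if $W$ is harmonic in the interior of $X_1$ and $\cE(W)\le0$, then
$|W|\le R$ over $X_0$. Put $E=E(W|X_1)$, and let $w$ be the value of $W$
at a base point above $X_0$. By (H3), a fixed finite set of generators of
$\Gamma$ moves $w$ by $O(E^{1/2})$. By (H3) and (H1), the mean of
$\langle W,\xi^0_v\rangle$ on the circle $t=1$ is
$\langle w,\xi_v\rangle+O(E^{1/2})$. Lemmas \ref{lemma:rounding} and
\ref{lemma:descent} show that \eqref{eq:pairing} applies to a norm at
distance $O(E^{1/2})$ from $w$. Since $\uc$ is stable and $\tr(w)=0$,
this gives
\[
 0\ge G(W,1)\ge E+\kappa|w|-O(E^{1/2})
\]
for some constant $\kappa>0$. So $E$ and $|w|$ are bounded, and (H3)
yields $R$.

Let $\cC$ be the set of equivariant maps with $d(W,W^0)\le R$ almost
everywhere, with the $L^2$ distance for the spherical area on $X$. It is
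a bounded complete $\mathrm{CAT}(0)$ space. On it, $\cE$ is convex, lower
semicontinuous and bounded below. Thus $\cE$ attains its minimum at some
$W\in\cC$, and $\cE(W)\le0$.

Fix $s\ge1$, and let $W'$ be obtained by replacing $W$ on $X_s$ as in
(H2). Then
\[
 \cE(W)-\cE(W')=E(W|X_s)-E(W'|X_s)\ge0.
\]
By the choice of $R$, we have $d(W',W^0)\le R$ over $X_0$. The map $W'$
is bounded over $X_s$, since projection onto a ball centered at the zero
norm is equivariant and does not increase energy. By (H4) and the maximum
principle, the inequality $d(W',W^0)\le R$ extends to the annuli
$0<t<s$. So $W'\in\cC$, and the minimality of $\cE(W)$ forces $W'=W$. As
$s$ is arbitrary, $W$ is harmonic.
\end{proof}

\section{Structure of the harmonic family}
\label{sec:structure}

Let $W$ be given by Theorem \ref{thm:existence}, and let
$N\ge\max\{2,\|\uc\|\}$. In this section, $C$ denotes various constants
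which are \emph{independent of $\uc$ and $N$}. Let $\Sigma\subset X$ be
the image of the set of non-regular points. It is closed and has zero
length, by Theorem \ref{thm:regularity}. So it disconnects no domain, and
almost all lines in a given direction avoid it.

Near a regular point, the norms $W_p$ have a common orthogonal basis
$(\ell_j)$, and the functions $b_j(p)=W_p(\ell_j)$ are harmonic. We call
them the \emph{branches} of the spectrum. Near such a point, for each
$\ell\ne0$, the function $W(\ell)$ is the maximum of some of the
branches.

\subsection{The spectrum}

\begin{lemma}
\label{lemma:spectrum}
The functions $\eta_j=2\,\partial b_j/\partial z$ are the roots of a
polynomial $y^n+\sigma_1y^{n-1}+\cdots+\sigma_n$ whose coefficients are
rational functions of degree at most $C$. They satisfy
\begin{equation}
\label{eq:gradient}
 |\eta_j(z)|\le CN/\dist(z,S).
\end{equation}
There is a set $Z\subset\bC$ of at most $C$ points, containing
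$S\cap\bC$, with the following property. On each simply connected domain
in $\bC\setminus Z$, the branches extend to $n$ harmonic functions which
list the spectrum of $W$, and any two of the $\eta_j$ are either
identical or nowhere equal.
\end{lemma}

\begin{proof}
The coefficients $\sigma_k$ are single-valued and holomorphic on
$X\setminus\Sigma$. They are locally bounded on $X$ by (H3), so they
extend holomorphically to $X$ by Painlev\'e's theorem.

Let $\phi_k$ be the sum of the $k$ largest elements of the spectrum of
$W$. It is locally Lipschitz on $X$, and subharmonic off $\Sigma$ as a
maximum of harmonic functions. Since $\Sigma$ has zero length, it is
subharmonic on $X$. Near $v\in S$, it differs by a bounded function from
$m_v\log|z_v|$, for some $m_v$ with $|m_v|\le nN$. So its Laplacian on
the sphere is the sum of a positive measure and of the point masses
$2\pi m_v$. The total mass is zero, hence the total variation is at most
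$CN$. Writing $\phi_k$ as a logarithmic potential, we deduce that
$\int_D|\nabla\phi_k|\le CN\rho$ for each disc $D$ of radius $\rho$.

Almost everywhere, we have $|\sigma_k|^{1/k}\le C\sum_j|\nabla\phi_j|$.
As $|\sigma_k|^{1/k}$ is subharmonic, the mean value inequality gives
$|\sigma_k(z)|^{1/k}\le CN/\dist(z,S)$. This proves \eqref{eq:gradient},
and shows that the $\sigma_k$ are rational of bounded degree.

Let $Z$ consist of $S\cap\bC$ and of the zeros of the discriminant of the
square-free part of the polynomial. On a simply connected domain $D$
avoiding $Z$, the distinct roots are holomorphic and nowhere equal. Fix a
primitive of each. Near a point of $D\setminus\Sigma$, each branch is the
real part of one of these primitives plus a constant. The resulting
unordered list of $n$ harmonic functions on $D$ is locally constant on
the connected set $D\setminus\Sigma$. So it is constant, and by
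continuity it gives the spectrum on all of $D$.
\end{proof}

It follows that $W$ has local Lipschitz constant at most $CN/\dist(z,S)$.
In the angular direction, we can do better.

\begin{lemma}
\label{lemma:circle}
For $v\in S$ and $0<r\le1$, the image under $W$ of one turn of the circle
$|z_v|=r$ has length at most $CNr^{1/n}$.
\end{lemma}

\begin{proof}
Put $y_j=2z_v\,\partial b_j/\partial z_v$, so that
$\partial b_j/\partial\theta=-\operatorname{Im}y_j$. By
\eqref{eq:gradient}, the $y_j/N$ are the roots of a monic polynomial
whose coefficients are holomorphic and bounded by $C$ on $|z_v|\le3/2$.
So each $y_j/N$ lies within $C|z_v|^{1/n}$ of a root of that polynomial
at $z_v=0$. It remains to see that those roots are real. Near $v$, each
$y_j$ is a holomorphic function of $z_v^{1/n!}$. After $n!$ turns, the
branch $b_j$ returns to itself, while its increment is
$-2\pi\,n!\operatorname{Im}y_j(0)$. Thus $y_j(0)$ is real.
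\end{proof}

\subsection{The key lemma}

We say that a path in $\cU$ is \emph{monotone} if it avoids $\Sigma$ and
$Z$ and if, along it, each difference of two branches is either constant,
or strictly monotone and non-zero at both ends.

\begin{lemma}
\label{lemma:key}
Let $(\ell_1,\dots,\ell_n)$ be a basis which is orthogonal for $W$ at
both ends of a monotone path. Then it is orthogonal at each point of the
path, and the functions $W(\ell_1),\dots,W(\ell_n)$ coincide along the
path with the branches, in some order.
\end{lemma}

\begin{proof}
Parametrize the path by $[0,1]$, and number the branches so that
$W(\ell_k)=b_k$ at $0$. Distinct branches meet at most once, and not at
the ends. Between two consecutive meeting times, $W(\ell_k)$ follows a
single branch. Suppose that it passes from $b_i$ to a distinct branch
$b_j$ at some time. Since it is locally a maximum of branches, we have
$b_j>b_i$ just after that time, and therefore $b_j(1)>b_i(1)$.

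Thus the value of $W(\ell_k)$ at $1$ is at least $b_k(1)$, with equality
only if $W(\ell_k)=b_k$ throughout. As the basis is orthogonal at $1$,
these values add up to $b_1(1)+\cdots+b_n(1)$. So equality holds for each
$k$. Orthogonality along the path then follows from \eqref{eq:Hadamard}.
\end{proof}

We use this lemma twice. The first application is local.

\begin{lemma}
\label{lemma:local}
There is a constant $\epsilon\in(0,1/10)$, independent of $\uc$, with the
following property. Let $p\in\cU$ lie above $z_0\notin Z$, and put
$\delta=\dist(z_0,Z)$. There are two points of the lifted disc of radius
$\delta$ about $p$ such that any basis $(\ell_k)$ adapted to the flags of
$W$ at these two points is orthogonal on the disc of radius
$\epsilon\delta$ about $p$, with harmonic functions $W(\ell_k)$.
\end{lemma}

\begin{proof}
Consider a pair with $\eta_i\ne\eta_j$. On the disc of radius $\delta$,
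the quotient of $\eta_i-\eta_j$ by its value at $z_0$ omits $0$. Being
algebraic of bounded degree, it takes the value $2$ at most $C$ times. By
a theorem of Montel, such functions form a normal family once the disc is
rescaled. They are thus equicontinuous at the center.

For each such pair, put $\beta=(b_i-b_j)/|\eta_i(z_0)-\eta_j(z_0)|$. The
gradients of these functions at $z_0$ are at most $n^2$ unit vectors.
Choose a unit vector $e$ whose scalar product with each of them has
absolute value at least $\kappa$, where $\kappa\in(0,1)$ depends only on
$n$. By equicontinuity, the gradients stay within $\kappa/2$ of their
central values on a disc of radius $\epsilon_1\delta$, with
$\epsilon_1\in(0,1)$ independent of $\uc$.

Put $A=10/\kappa$. Among the numbers $s=\epsilon_1\delta A^{-2m}$ with
$1\le m\le n^2+1$, there is one for which no $|\beta(z_0)|$ lies in the
interval $(s/A,As)$. Consider the rectangle
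\[
 \{z_0+\tau e+\sigma\mathrm{i}e\,;\,|\tau|\le s,\ |\sigma|\le s/A\}.
\]
On it, each $\beta$ is strictly monotone in $\tau$. If
$|\beta(z_0)|\ge As$, then $\beta$ has no zero in the rectangle. If
$|\beta(z_0)|\le s/A$, then $|\beta|\ge\kappa s/2-3s/A>0$ on the sides
$\tau=\pm s$. So, along each of these two sides, every gap is either zero
throughout or positive throughout, and the flag of $W$ is constant.

For almost all $\sigma$, the segment joining the two sides is a monotone
path. Apply Lemma \ref{lemma:key} to a basis adapted to the two flags.
The branch followed by $W(\ell_k)$ is determined on the side $\tau=s$, so
it does not depend on $\sigma$. By continuity, the conclusion holds on
the whole rectangle, which contains the disc of radius $s/A$.
\end{proof}

The second application is the source of uniformity in $\uc$.

\begin{lemma}
\label{lemma:finite}
Let $\Omega'$ be a fixed finite union of tiles. At most $C$ subspaces of
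$\cK^n$ occur in the flags of the norms $W_p$ with $p\in\Omega'$.
\end{lemma}

\begin{proof}
By equivariance, it suffices to treat one tile. A subspace which occurs
at a point occurs on a neighborhood of it, so we may disregard any subset
with empty interior.

Write $z=x+\mathrm{i}y$. Remove from $\bC$ the cuts, the set $Z$, and the
points where some non-constant difference $\eta_i-\eta_j$ is real. By
Lemma \ref{lemma:spectrum}, the removed set is semi-algebraic, of
dimension at most $1$ and of bounded complexity. Cylindrical
decomposition \cite[Chapter 2]{BCR1998} divides its complement, up to a
set of dimension $1$, into at most $C$ open cells of bounded complexity.
Each cell admits a semi-algebraic homeomorphism of bounded complexity
onto a product $J\times(0,1)$ which preserves the coordinate $x$, where
$J$ is an interval. On a cell, the derivative
$\partial(b_i-b_j)/\partial y=-\operatorname{Im}(\eta_i-\eta_j)$ vanishes
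identically or nowhere.

Fix a cell. For $0<\tau<1/2$, consider the two curves corresponding to
$J\times\{\tau\}$ and $J\times\{1-\tau\}$. Along them, the derivative of
each $b_i-b_j$ is semi-algebraic, of complexity bounded independently of
$\tau$. By Rolle's theorem, we can divide $J$, up to finitely many
points, into at most $C$ open intervals over which each $b_i-b_j$ has
constant sign ($+$, $0$ or $-$) on each curve. For all but countably many
$\tau$, the sign $0$ does not occur for the differences which are
strictly monotone in $y$. Indeed, such a difference has at most one zero
above each rational $x$.

Take such a $\tau$ and one of the intervals. Over it, the flag of $W$ is
constant on each of the two curves, and almost all vertical segments
joining them are monotone paths. By Lemma \ref{lemma:key}, the subspaces
which occur on these segments are spanned by parts of a single basis. So
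at most $2^nC$ subspaces occur between the two curves. This bound does
not depend on $\tau$, and we conclude by letting $\tau$ tend to $0$.
\end{proof}

\subsection{An atlas}

By a \emph{chart} we mean a disc $D$ in $\bP^1(\bC)$, with a lift of
$D\cap X$ to $\cU$, a basis $(\ell_1,\dots,\ell_n)$ of $\cK^n$, and
harmonic functions $w_1,\dots,w_n$ on $D\cap X$, such that the following
holds. For each point $p$ of the lift, lying above $z$, the norm $W_p$ is
at distance at most $C$ from the norm for which $(\ell_k)$ is orthogonal
with values $w_k(z)$.

\begin{lemma}
\label{lemma:atlas}
Suppose that $N$ exceeds a suitable constant, and put $r=N^{-2n}$. The
sphere is covered by charts of the following two kinds.
\begin{itemize}
\item[(i)] For each $v\in S$, the disc $D_v=\{|z_v|<r\}$, lifted to
$\cU_v$, with a basis in $\cK_v^n$ and with
$w_k=-\xi_v(\ell_k)\log|z_v|+\text{constant}$.
\item[(ii)] At most $C\log N$ discs $D_\alpha$ satisfying the hypotheses
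of Lemma \ref{lemma:mean}, lifted to $\Omega$, with bases in $\cR^n$.
\end{itemize}
These charts involve at most $C$ distinct bases. They admit a subordinate
smooth partition of unity $(\chi_v,\chi_\alpha)$ with $\chi_v=1$ near $v$
and $|\Delta\chi_\alpha|\le C/\mathrm{area}(D_\alpha)$.
\end{lemma}

\begin{proof}
Fix $v\in S$, and let $w$ be the value of $W$ at a point of
$\Omega\cap\cU_v$ with $|z_v|=r$. By Lemma \ref{lemma:circle}, the image
of one turn of this circle has length at most $1$. Apply Lemma
\ref{lemma:rounding} with $G=\{\gamma_v\}$. The flags of $w^\flat$ and of
$\xi_v$ are defined over $\cK_v$, so these norms have a common orthogonal
basis $(\ell_k)$ in $\cK_v^n$. Put
\[
 w_k=w^\flat(\ell_k)-\xi_v(\ell_k)\log(|z_v|/r).
\]
These data define a harmonic map $W'$ into an apartment, with values
fixed by $\gamma_v$, at bounded distance from $t\xi_v$. The function
$d(W,W')^2$ is thus single-valued, bounded and subharmonic on the
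punctured disc. It is at most $C$ on the boundary, hence everywhere. This
gives the charts (i).

Let $Y$ be the set of points with $|z_v|\ge r/2$ for all $v\in S$. Put
$\delta(z)=\max\{\dist(z,Z),r^2\}$. For $z\in Y$, we have
$\delta(z)\le\dist(z,S)$. Consider the disc of center $z$ and radius
$\epsilon\delta(z)$, lifted to $\Omega$. If $\dist(z,Z)\ge r^2$, Lemma
\ref{lemma:local} makes it a chart. Otherwise $W$ varies on it by at most
$CNr\le1$, by \eqref{eq:gradient}. We then obtain a chart by taking a
basis adapted to the flag at the center, with constant $w_k$. In both
cases, the basis need only be adapted to two flags occurring over a fixed
finite union of tiles. We choose one basis for each pair of such flags,
and clear denominators. By Lemma \ref{lemma:finite}, at most $C$ bases
are needed.

Choose a maximal family of points $z_\alpha\in Y$ for which the discs of
radii $\epsilon\delta(z_\alpha)/10$ are disjoint, and let $D_\alpha$ be
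the corresponding discs of radii $\epsilon\delta(z_\alpha)$. Since
$\delta$ is $1$-Lipschitz, the discs $\frac12D_\alpha$ cover $Y$.
Moreover, each $D_\alpha$ meets at most $C$ others, all of comparable
radius. They lie in a disc $|z|\le C/r$, and their number is at most
\[
 C\int_{|z|\le C/r}\delta(z)^{-2}\le C\log(1/r),
\]
because $Z$ has at most $C$ points. For large $N$, they satisfy the
hypotheses of Lemma \ref{lemma:mean} with $r^2$ in place of $r$.

Finally, take standard cut-off functions $\theta_\alpha$ supported in
$D_\alpha$ and equal to $1$ on $\frac12D_\alpha$. Put
$\chi_\alpha=\theta_\alpha\prod_{\beta<\alpha}(1-\theta_\beta)$. The
function $1-\sum\chi_\alpha$ vanishes on $Y$, and we let $\chi_v$ be its
restriction to $D_v$.
\end{proof}

\section{The stable case}
\label{sec:stable}

For a weight $\uc$ and a real number $t$, we consider the points
$\ux\in\cO_S^n$ satisfying
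\begin{equation}
\label{eq:system}
 \ord_vM_{v,i}(\ux)\ge c_{v,i}\quad(v\in S\setminus\{\infty\}),\qquad
 \ord_\infty M_{\infty,i}(\ux)\ge c_{\infty,i}-t
\end{equation}
for $i=1,\dots,n$. From now on, constants may depend on the system $\uM$,
but not on $\uc$, $t$ or $\ux$.

\begin{theorem}
\label{thm:stable}
If $\uc$ is stable and \eqref{eq:system} has a non-zero solution, then
$t\ge-C\Lambda(\|\uc\|)$.
\end{theorem}

\begin{proof}
Put $N=\|\uc\|+N_0$ for a large constant $N_0$, and take the charts of
Lemma \ref{lemma:atlas}. List the vectors of their bases as
$\ell_1,\dots,\ell_m$. By allowing repetitions, we may assume that $m$ is
independent of $\uc$. We have no control on these vectors as functions,
so we begin by replacing them.

Define the \emph{type} of an $m$-tuple $(\ell_1,\dots,\ell_m)$ in $\cK^n$
as the following information: which $\ell_k$ lie in $\cR^n$, which lie in
$\cK_v^n$ for each $v\in S$, and which subfamilies of
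\[
 (\gamma\ell_k)_{\gamma\in\Gamma_0,\,1\le k\le m},\quad
 (M_{v,i})_{v\in S,\,1\le i\le n}
\]
are linearly independent over $\cK$. There are finitely many types. We
choose once and for all one tuple of each type that occurs, and denote by
$(\ell_1^*,\dots,\ell^*_m)$ the chosen tuple with the same type as ours.
When a member of the above family is expanded in a basis taken from the
family, the type determines which coefficients vanish. For the starred
tuples, the non-zero coefficients belong to a finite subset $\mathcal{G}$
of $\cK^\times$ which is independent of $\uc$.

Let $\ux$ be a non-zero solution of \eqref{eq:system}. For a chart $a$ of
either kind, with basis $(\ell_{a,k})$ and functions $w_{a,k}$, define
\[
 \Phi_a(z)=\max_{1\le k\le n}
   \big(\log|\ell^*_{a,k}(p)\cdot\ux(z)|-w_{a,k}(z)\big),
\]
where $p$ lies above $z$ in the lift of the chart. It is not identically
$-\infty$, since the $\ell^*_{a,k}$ form a basis. For a chart of kind
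(ii), it is subharmonic.

Consider the chart at $v\in S$. The vectors $\ell^*_{v,k}$ are
meromorphic at $v$, with no other pole in $D_v$ if $N_0$ is large. Each
is a combination, with coefficients in $\mathcal{G}\cap\cK_v$, of forms
$M_{v,i}$ with $c_{v,i}\ge-\xi_v(\ell_{v,k})$. Put $t_\infty=t$ and
$t_v=0$ for $v\ne\infty$. Then \eqref{eq:system} gives
\[
 \ord_v(\ell^*_{v,k}\cdot\ux)\ge-\xi_v(\ell_{v,k})-t_v-C.
\]
So $\Phi_v+(t_v+C)\log|z_v|$ is subharmonic on $D_v$. Summing over all
charts, we obtain
\begin{equation}
\label{eq:lower}
 \sum_a\int\Phi_a\,\Delta\chi_a\ge-2\pi t-C.
\end{equation}

Now let $z\in X$ lie in two charts $a$ and $b$. Choose corresponding
lifts $p_a,p_b\in\Omega$, and write $p_a=\gamma p_b$ with
$\gamma\in\Gamma_0$. Expand
\[
 \gamma\ell^*_{b,k}=\sum_jg_{k,j}\,\ell^*_{a,j}.
\]
If $g_{k,j}\ne0$, then $\ell_{a,j}$ occurs in the expansion of
$\gamma\ell_{b,k}$. By the definition of a chart and the equivariance of
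$W$, this implies
\[
 w_{a,j}(z)\le W_{p_a}(\gamma\ell_{b,k})+C
 =W_{p_b}(\ell_{b,k})+C\le w_{b,k}(z)+2C.
\]
Since $\ell^*_{b,k}(p_b)=\sum_jg_{k,j}(p_a)\ell^*_{a,j}(p_a)$, we deduce
that $\Phi_b\le\Phi_a+\psi$ almost everywhere on the overlap, where
\[
 \psi(z)=C+\sum_{g\in\mathcal{G}}\
   \sum_{p\in\Omega\text{ above }z}\big|\log|g(p)|\big|.
\]
By symmetry, $|\Phi_a-\Phi_b|\le\psi$. By Lemma \ref{lemma:mean}, the mean
value of $\psi$ on each disc $D_\alpha$ of kind (ii) is at most
$C\log N$.

As $\sum_a\Delta\chi_a=0$, we may subtract from all the $\Phi_a$, at each
point, the value of one of them. The same identity shows that
$\sum_v|\Delta\chi_v|\le\sum_\alpha|\Delta\chi_\alpha|$. Hence
\[
 \sum_a\int\Phi_a\,\Delta\chi_a
 \le2\sum_\alpha\int_{D_\alpha}\psi\,|\Delta\chi_\alpha|
 \le C(\log N)^2,
\]
because there are at most $C\log N$ discs $D_\alpha$. Comparison with
\eqref{eq:lower} completes the proof.
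\end{proof}

\section{The successive minima}
\label{sec:minima}

Let $\uM$ be a system in dimension $n\ge1$, and let $\uc$ be any weight.
For $j=1,\dots,n$, let $L_j(\uc)$ be the least $t$ for which the
solutions of \eqref{eq:system} in $\cO_S^n$ span a space of dimension at
least $j$. Consider the lower boundary of the convex hull of the points
$(\dim U,\uc(U))$, where $U$ runs through the subspaces of $K^n$. Let
$\mu_j(\uc)$ be its slope on $[j-1,j]$. Then
$\mu_1(\uc)\le\cdots\le\mu_n(\uc)$, these numbers add up to $\uc(K^n)$,
and $\mu_1(\uc)$ is the minimum of $\uc(U)/\dim U$ over $U\ne0$.

The sets $I$ which enter the definition of $c_v(U)$ do not depend on
$\uc$. They divide the subspaces of $K^n$ into finitely many classes, on
each of which $\dim U$ and the function $\uc\mapsto\uc(U)$ are fixed. Let
$\cV$ consist of one subspace from each class.

\begin{theorem}
\label{thm:parametric}
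There is a constant $C$, depending only on $\uM$, such that
\[
 |L_j(\uc)-\mu_j(\uc)|\le C\Lambda(\|\uc\|)\quad(1\le j\le n)
\]
for each weight $\uc$. Moreover, for each $\uc$ and $j$, some $U\in\cV$
of dimension less than $j$ contains all solutions of \eqref{eq:system}
with $t<\mu_j(\uc)-C\Lambda(\|\uc\|)$.
\end{theorem}

\begin{proof}
Let $U\in\cV$ with $0\ne U\ne K^n$. Since $\cO_S$ is principal, some
basis of $\cO_S^n$ starts with a basis of $U$. We use it to define
coordinates on $U$ and on $K^n/U$. For each $v\in S$, choose a set $I_v$
realizing $c_v(U)$.

On $U$, consider the forms $M_{v,i}$ with weights $c_{v,i}$, for
$i\in I_v$. By \eqref{eq:Mprime}, each remaining form restricts to a
combination of these with weights at least as large. So the subspaces of
$U$ have the same weights for this system as for $\uM$.

On $K^n/U$, consider the forms $M'_{v,j}$ with weights $c_{v,j}$, for
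$j\notin I_v$. By \eqref{eq:trace}, a subspace $U'/U$ has weight
$\uc(U')-\uc(U)$ for this system. Let $\ux\notin U$ be a solution of
\eqref{eq:system}. By \eqref{eq:Mprime}, its image, multiplied by a fixed
power of $\prod_{v\in S\cap\bC}(T-v)$, is a non-zero solution for the
quotient with $t$ replaced by $t+C$. As $\uc$ and $U$ vary, only finitely
many systems arise in these two ways.

We first show by induction on $n$ that
$L_1(\uc)\ge\mu_1(\uc)-C\Lambda(\|\uc\|)$. For $n=1$, this follows from
the product formula. Let $n\ge2$. Suppose that the minimum defining
$\mu_1(\uc)$ is attained by a proper subspace $U$, which we may take in
$\cV$. The least slopes of $U$ and of $K^n/U$ are then at least
$\mu_1(\uc)$. A non-zero solution either lies in $U$ or has non-zero
image in $K^n/U$, so the induction hypothesis applies. Otherwise,
subtracting $\mu_1(\uc)$ from each $c_{\infty,i}$ yields a stable weight
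of size at most $C\|\uc\|$, and Theorem \ref{thm:stable} applies with $t$
replaced by $t-\mu_1(\uc)$.

For general $j$, choose $U\in\cV$ representing the left end of the side
of the polygon above $[j-1,j]$. Then $\dim U<j$, and the least slope of
$K^n/U$ is $\mu_j(\uc)$. Applying the preceding estimate to $K^n/U$ gives
the second assertion of the theorem, and so
$L_j(\uc)\ge\mu_j(\uc)-C\Lambda(\|\uc\|)$.

Finally, the conditions \eqref{eq:system} at the finite places define a
lattice over $\bC[T]$ whose covolume has logarithm
$\sum_{v\ne\infty}c_v(K^n)+O(1)$. For $t=0$, those at $\infty$ define a
convex body whose volume has logarithm $-c_\infty(K^n)+O(1)$. By Mahler's
analogue of Minkowski's second theorem (\cite[\S9]{Ma1941}, see
\cite[Theorem 2.1]{RW2017}), the product of the successive minima is the
quotient of the covolume by the volume. Thus
$\sum_jL_j(\uc)=\sum_j\mu_j(\uc)+O(1)$, and the lower bounds imply the
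upper bounds.
\end{proof}

\begin{proof}[Proof of Theorem A]
Enlarge $S$ so that it contains $0$, $\infty$ and the singular points of
all the equations involved, using the coordinate forms at the new places.
This only increases the left hand side of the inequality, and the given
forms now constitute a system. We exclude the proper subspaces in $\cV$
and the kernels of the forms $M_{v,i}$ in $K^n$.

Let $\ux$ lie outside these subspaces. We may assume that its coordinates
are coprime polynomials, so that $\sum_{v\in S}\ord_v(\ux)=-h(\ux)$. Put
$c_{v,i}=\ord_vM_{v,i}(\ux)$. We have to bound $B=\uc(K^n)$ from above,
and may assume that $B>0$. Since each $c_{v,i}$ is at least $-h(\ux)-C$,
we have $\|\uc\|\le B+C(h(\ux)+1)$. The point $\ux$ satisfies
\eqref{eq:system} with $t=0$. So Theorem \ref{thm:parametric} with $j=n$
gives
\[
 B\le n\mu_n(\uc)\le C\Lambda\big(B+h(\ux)\big),
\]
which implies $B\le C\Lambda(h(\ux))$.
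\end{proof}

\section{An adelic estimate}
\label{sec:adelic}

The next result is the Fuchsian counterpart of the estimate for
exponential functions in \cite[Theorem 6.1]{RW2017}. The functions
attached to different points need not be related to each other.

\begin{theorem}
\label{thm:adelic}
Let $\alpha_1,\dots,\alpha_s$ be distinct complex numbers. For each $j$,
let $\uf_j\in K_{\alpha_j}^n$ have Fuchsian coordinates which are
linearly independent over $K$. There is a constant $C$ such that each
$n$-tuple $\ua=(a_1,\dots,a_n)$ of non-zero polynomials of degree at most
$d$ satisfies
\[
 |a_1|_\infty\cdots|a_n|_\infty\prod_{j=1}^s
 \Big(\|\ua\|_{\alpha_j}^{-1}|a_1|_{\alpha_j}\cdots|a_n|_{\alpha_j}
      |\ua\cdot\uf_j|_{\alpha_j}\Big)\ge\mathrm{e}^{-C\Lambda(d)}.
\]
\end{theorem}

\begin{proof}
We have to bound from above the quantity
\[
 B(\ua)=\sum_{j=1}^s\Big(\ord_{\alpha_j}(\ua\cdot\uf_j)
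   +\sum_{i=1}^n\ord_{\alpha_j}(a_i)-\ord_{\alpha_j}(\ua)\Big)
   -\sum_{i=1}^n\deg(a_i).
\]
We proceed by induction on $n$. For $n=1$, it is bounded because
$\sum_j\ord_{\alpha_j}(a_1)\le\deg(a_1)$.

Let $n\ge2$. At $\infty$, take the coordinate forms. At $\alpha_j$, take
the form $\ux\mapsto\ux\cdot\uf_j$ and all coordinate forms except one at
which $\ua$ has least order. There are finitely many such choices. Since
$h(\ua)\le\max_i\deg(a_i)-\sum_j\ord_{\alpha_j}(\ua)$, Theorem A gives
$B(\ua)\le C\Lambda(d)$ unless $\ua$ lies in one of finitely many
hyperplanes.

On such a hyperplane, we have $a_n=\sum_{i<n}\kappa_ia_i$ with fixed
$\kappa_i\in K$, after renumbering. Put $\ua'=(a_1,\dots,a_{n-1})$. Then
$\ua\cdot\uf_j=\ua'\cdot\uf'_j$, where the coordinates
$f_{j,i}+\kappa_if_{j,n}$ of $\uf'_j$ are Fuchsian and linearly
independent over $K$. We also have
$\ord_{\alpha_j}(\ua)=\ord_{\alpha_j}(\ua')+O(1)$ and
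$\sum_j\ord_{\alpha_j}(a_n)\le\deg(a_n)$. So $B(\ua)\le B(\ua')+O(1)$,
where $B(\ua')$ is formed with the $\uf'_j$, and the induction hypothesis
applies.
\end{proof}

\begin{proof}[Proof of Theorem B]
The first assertion follows from Theorem \ref{thm:adelic} with $s=1$ and
$\alpha_1=0$. For the second, recall from \cite[Theorem A]{RW2017} that
the functions $L_{\uu,1}\le\cdots\le L_{\uu,n}$ are non-negative and
$1$-Lipschitz, take integer values at integers, and add up to $q$.

Let $q\ge0$ be an integer and put $t=L_{\uu,1}(q)\le q$. Choose a
non-zero $\ux\in\bC[T]^n$ with $\|\ux\|_\infty\le\mathrm{e}^t$ and
$|\uu\cdot\ux|_\infty\le\mathrm{e}^{t-q}$. The polynomials
$a_i=T^tx_i(1/T)$ have degree at most $t$ and satisfy
$\ord_0(\sum a_if_i)\ge q$. The first assertion, applied to the indices
with $a_i\ne0$, gives $q\le nt+C\Lambda(q)$. So each $L_{\uu,i}(q)$ is at
least $q/n-C\Lambda(q)$. As their sum is $q$, the result follows.
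\end{proof}

We end with two consequences at the place $\infty$. The first shows that
Baker's inequality for exponential functions \cite{Ba1964} holds for
every Fuchsian point, up to a factor $\exp(-C(\log\log H)^2)$ where
$H=\|\ua\|_\infty$.

\begin{corollary}
Let $\uu\in K_\infty^n$ have Fuchsian coordinates which are linearly
independent over $K$. For all non-zero polynomials $a_1,\dots,a_n$ of
degree at most $d$, we have
\[
 |\ua\cdot\uu|_\infty\prod_{i=2}^n|a_i|_\infty\ge\mathrm{e}^{-C\Lambda(d)}.
\]
\end{corollary}

\begin{proof}
We use the change of variables of \cite[\S6]{RW2017}. We may assume that
$d=\max_i\deg(a_i)$. Put $\ux=T^d\ua(1/T)$ and $\uf=\uu(1/T)$. Then
$\|\ux\|_0=1$, $|x_i|_\infty|x_i|_0\le|a_i|_\infty$ and
$|\ux\cdot\uf|_0=\mathrm{e}^{-d}|\ua\cdot\uu|_\infty$. Apply Theorem
\ref{thm:adelic} to $\ux$ at the point $0$, and use
$|a_1|_\infty\le\mathrm{e}^d$.
\end{proof}

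\begin{corollary}
Let $\zeta\in K_\infty\setminus K$ be a quotient of two Fuchsian series.
Then the $k$-th partial quotient of its continued fraction has degree
$O(\Lambda(k))$.
\end{corollary}

\begin{proof}
Let $d_k$ be the degree of the denominator of the $k$-th convergent. The
previous corollary with $n=2$ gives $d_{k+1}-d_k\le C\Lambda(d_k)$. This
implies $d_k=O(k^2)$, and so $d_{k+1}-d_k=O(\Lambda(k))$.
\end{proof}

\end{document}
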